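\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\RR}{\mathbb R}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Exponential bounds for scarring on compact quotients of $\SL_n(\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study joint eigenfunctions of the invariant differential operators on compact quotients of $\SL_n(\RR)/\mathrm{SO}(n)$, with large regular spectral parameter. For every cocompact lattice, each quantum limit has a Haar component of weight at least $1-Ce^{-cn}$, with absolute constants. No Hecke operators are used. The main step is an exponential bound for the mass of closed orbits of large Levi subgroups such as $\mathrm{GL}_{n-1}$, which the known entropy bounds do not control.
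\end{abstract}

\section{Statement of Results}

We show that quantum unique ergodicity holds on every compact quotient of $\SL_n(\RR)/\mathrm{SO}(n)$ up to an error which is exponentially small in $n$. The spectral parameter is assumed to stay away from the walls of the Weyl chamber, as in \eqref{eq:reg}. The proof combines a dispersion estimate at the Ehrenfest time with the measure rigidity results of \cite{EK,EKL,Ra}.

Let $G=\SL_n(\RR)$, $n\ge3$, and $K=\mathrm{SO}(n)$. Let $A$ be the group of positive diagonal matrices in $G$, let $\Gamma<G$ be a cocompact lattice, and let $dx$ be the Haar probability measure on $X=\Gamma\backslash G$. Consider a sequence of $L^2$-normalized functions $\psi$ on $X/K$ which are eigenfunctions of all invariant differential operators. Write $\nu\in\RR^n$, with $\sum\nu_k=0$, for the imaginary part of the spectral parameter. The sequence is \emph{regular} if
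\begin{equation}\label{eq:reg}
|\nu|\to\infty,\qquad \liminf\ \min_{k\ne l}\frac{|\nu_k-\nu_l|}{|\nu|}>0 .
\end{equation}
The higher rank form of the Rudnick--Sarnak conjecture \cite{RS}, stated in \cite[\S1]{SV1}, asks whether the probability measures $|\psi|^2dx$ converge to the volume.

\begin{thm}
There are absolute constants $c,C>0$ with the following property. Let $\Gamma$ be any cocompact lattice in $\SL_n(\RR)$, and let $\bar\mu$ be a weak-$*$ limit on $X/K$ of $|\psi|^2dx$ along a regular sequence. Then $\bar\mu$ is the projection of an $A$-invariant probability measure $\mu$ on $X$, the limit of the microlocal lifts of \S\ref{s:lift}, and
\begin{equation}\label{eq:main}
\mu\ \ge\ (1-Ce^{-cn})\,dx .
\end{equation}
In particular, for every regular sequence and every $f\in C(X/K)$,
\[
\limsup\Big|\int f|\psi|^2dx-\int f\,dx\Big|\le 2Ce^{-cn}\|f\|_\infty .
\]
\end{thm}

The largest $w$ with $\mu\ge w\,dx$ is called the weight of the Haar component. The closest earlier work is that of Anantharaman and Silberman \cite{AS}, who extended the entropy bounds of \cite{An,AN} to locally symmetric spaces. They proved that $w\ge1/4$ for $n=3$. For lattices associated with division algebras over $\mathbb Q$ they proved
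\[
w\ge\frac{(n+1)/2-t}{n-t},
\]
where $t$ is the largest proper divisor of $n$. This bound never exceeds $1/2$.

For general lattices and $n\ge4$, they left open whether $w>0$. The obstruction they identify is that subgroups such as $\mathrm{GL}_{n-1}$ can have closed orbits, as happens for lattices defined by Hermitian forms. These orbits carry measures of nearly maximal entropy. The theorem answers this question for all large $n$, and Proposition \ref{p:levi} shows that the mass of these orbits is exponentially small.

Full equidistribution is known under further hypotheses. For Hecke eigenfunctions it was proved on compact congruence surfaces by Lindenstrauss \cite{Li}, and for division algebras of prime degree by Silberman and Venkatesh \cite{SV2}. Brooks and Lindenstrauss \cite{BL} treat irreducible quotients of $\mathbb H\times\mathbb H$ with one spectral parameter bounded.

In \S\ref{s:lift} we construct a lift which is nearly $A$-invariant for logarithmically long times. In \S\ref{s:disp} we prove an uncertainty principle along one root at a time. The idea that concentration in the future excludes concentration in the past, one Ehrenfest time away, comes from \cite{FN,AN}. Uncertainty along a single fastest direction was used in \cite{DJ,ADM}. In \S\ref{s:rig} measure rigidity divides the non-Haar components into two families, and in \S\ref{s:mass} we bound the mass of each.

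\section{Review of the microlocal lift}\label{s:lift}

Our lift is a version of the one in \cite{Ze,SV1}, built from localized vectors as in \cite{NV}. We give proofs because we need estimates for long times.

Put $h=1/|\nu|$ and $T=\log(1/h)$. Limits are taken along the sequence, and we pass to subsequences freely. Implied constants may depend on $n$, $\Gamma$ and the sequence, unless they are called absolute.

A root is a pair $\beta=(k,l)$ with $k\ne l$. We write $-\beta=(l,k)$, and $\beta(H)=H_k-H_l$ for $H\in\RR^n$. The elementary matrix $E_\beta$ also denotes the vector field on $X$ generating right translation by $u_\beta(s)=\exp(sE_\beta)$. Let $a(H)\in A$ be proportional to $\operatorname{diag}(e^{-H_1},\dots,e^{-H_n})$. Put $|H|=\max_\beta\beta(H)$ and $f^H(x)=f(xa(H))$. Then
\begin{equation}\label{eq:der}
E_\beta(f^H)=e^{\beta(H)}(E_\beta f)^H .
\end{equation}

The function $\psi$ generates an irreducible spherical subrepresentation of $L^2(X)$. By unitarity and \eqref{eq:reg}, it is the unitary principal series with parameter $i\nu$; see \cite[\S2]{SV1}. Order $\nu_1<\dots<\nu_n$, and realize it on functions satisfying
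\[
F(by)=\prod_k|b_{kk}|^{i\nu_k+(n+1)/2-k}\,F(y),\qquad b\text{ upper triangular},\ y\in G.
\]
The norm is the $L^2$ norm on the lower unipotent group.

Call $\beta=(k,l)$ positive if $k>l$. There are $d=n(n-1)/2$ positive roots. For each of them put
\[
h_\beta=(\nu_k-\nu_l)^{-1}\asymp h,\qquad P_\beta=h_\beta^{1/2}E_\beta,\qquad Q_\beta=h_\beta^{1/2}E_{-\beta}.
\]
We define an isometry $\varphi\mapsto v[\varphi]$ from $L^2(\RR^d)$ into $L^2(X)$ by
\[
v[\varphi]\Big(\mathrm{Id}+\sum_{\beta>0}h_\beta^{1/2}z_\beta E_\beta\Big)=\Big(\prod_{\beta>0}h_\beta^{-1/4}\Big)\varphi(z).
\]
For Schwartz functions $\varphi$ we have
\begin{equation}\label{eq:heis}
P_\beta v[\varphi]=v[\partial_{z_\beta}\varphi]+O(h^{1/2}),\qquad
Q_\beta v[\varphi]=v[iz_\beta\varphi]+O(h^{1/2}).
\end{equation}
To check this, let $y$ be strictly lower triangular. The action of $E$ at $\mathrm{Id}+y$ is given by the diagonal part of $\operatorname{Ad}(\mathrm{Id}+y)E$, which acts as a multiplier, and its lower part, which acts as a vector field. For $E=E_\beta$ these parts are $0$ and $E_\beta+O(|y|)$. For $E=E_{-\beta}$ they are $y_{kl}(E_{kk}-E_{ll})+O(|y|^2)$ and $O(|y|)$. All remainders are polynomial in $y$.

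The errors in \eqref{eq:heis} are therefore of the form $h^{1/2}v[\varphi']$, with $\varphi'$ bounded in Schwartz space, so \eqref{eq:heis} can be iterated. By Duhamel's formula, $e^{sP_\beta}$ and $e^{sQ_\beta}$ act on $v[\varphi]$ as translation and modulation in $z_\beta$, up to $o(1)$.

For $t\in(0,\infty)^d$ let
\[
v_t=v\Big[\prod_{\beta>0}(t_\beta/\pi)^{1/4}e^{-t_\beta z_\beta^2/2}\Big].
\]
Then $(P_\beta-it_\beta Q_\beta)v_t=O(h^{1/2})$. Directly from the model,
\begin{equation}\label{eq:squeeze}
|v_t^H|=|v_{t'}|,\qquad t'_\beta=e^{2\beta(H)}t_\beta .
\end{equation}
The \emph{lift} of $\psi$ is the probability measure $\mu_h=|v_{(1,\dots,1)}|^2dx$. We assume that $\mu_h\to\mu$, and write $\|f\|_h=\int|f|\,d\mu_h$.

\begin{lem}\label{l:transport}
Let $f$ be Lipschitz, with $|f|\le1$. Uniformly for $t$ in a compact set and for $H\in\RR^n$,
\begin{align}
t_\beta\partial_{t_\beta}\int f|v_t|^2dx&=O\big(\|P_\beta f\|_\infty+\|Q_\beta f\|_\infty+h^{1/2}\big),\label{eq:dt}\\
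\int (f^H-f)\,d\mu_h&=O(h^{1/2})\Big(|H|+\sum_\gamma\big(\|E_\gamma f\|_\infty+\|E_\gamma (f^H)\|_\infty\big)\Big),\label{eq:transport}
\end{align}
where $\gamma$ runs over all roots. The measure $\mu$ is $A$-invariant and projects to $\bar\mu$.
\end{lem}

We record the form in which the lemma is most often used. An \emph{observable} is a sequence of Lipschitz functions $f:X\to[0,1]$ indexed by $h$. It has \emph{order} $r=r(h)$ if $\operatorname{Lip}f=O(e^r)$. It is \emph{slow} if $h^{1/2}\operatorname{Lip}f\to0$. By \eqref{eq:transport},
\begin{equation}\label{eq:stat}
\int f^Hd\mu_h=\int f\,d\mu_h+o(1)\quad\text{if $f$ and $f^H$ are slow and }|H|=O(T).
\end{equation}
This holds uniformly over uniformly slow families. Applied to $|f-g|$, it shows that such translations preserve $\|f-g\|_h$ up to $o(1)$.

\begin{proof}[Proof of Lemma \ref{l:transport}]
Drop the index $\beta$. By \eqref{eq:heis}, $(tQ^2-t^{-1}P^2)v_t=4t\partial_tv_t+O(h^{1/2})$ in $L^2$, and $t|Qv_t|^2-t^{-1}|Pv_t|^2=O(h^{1/2})$ in $L^1$. Hence
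\[
4t\partial_t|v_t|^2=(tQ^2-t^{-1}P^2)|v_t|^2+O_{L^1}(h^{1/2}).
\]
Since $P|v_t|^2$ and $Q|v_t|^2$ are bounded in $L^1$, one integration by parts gives \eqref{eq:dt}.

By \eqref{eq:der}, \eqref{eq:squeeze} and \eqref{eq:dt},
\[
\frac d{ds}\int f^{sH}d\mu_h=O(h^{1/2})\sum_\gamma|\gamma(H)|\big(1+e^{s\gamma(H)}\|E_\gamma f\|_\infty\big).
\]
Integrating over $s\in[0,1]$ gives \eqref{eq:transport}, and with it the invariance of $\mu$.

It remains to identify the projection of $\mu$. Let $b\ge0$ be a smooth $K$-invariant function of integral one on the symmetric traceless matrices, supported in a small ball about $0$. View $\nu$ as a diagonal matrix. For $w\in L^2(X/K)$ put
\[
\Theta w(x)=h^{-d/4}\int b(\xi)\,e^{-ih^{1/2}\tr(\nu\xi)}\,w(xe^{h^{1/2}\xi})\,d\xi .
\]
For $k\in K$, the number $h^{d/4}\Theta w(xk)$ is the Fourier transform of $b(\xi)w(xe^{h^{1/2}\xi})$ at $h^{1/2}k\nu k^{-1}$. By \eqref{eq:reg}, the image of $h^{-d/2}dk$ under $k\mapsto h^{1/2}k\nu k^{-1}$ gives bounded mass to unit balls. Plancherel's theorem and the Sobolev inequality on unit balls then give $\|\Theta\|=O(1)$.

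Inserting the factor $f(x)-f(xe^{h^{1/2}\xi})$ in this argument gives $\|f\Theta-\Theta f\|\to0$ for $f\in C(X/K)$. The vector $\Theta^*\Theta\psi$ is $K$-invariant and lies in our representation, so it equals $\|\Theta\psi\|^2\psi$. Thus
\begin{equation}\label{eq:proj}
\langle f\Theta\psi,\Theta\psi\rangle=\|\Theta\psi\|^2\langle f\psi,\psi\rangle+o(1).
\end{equation}

In the model, the value of $\Theta\psi$ at $k\in K$ is, up to a normalizing constant,
\[
h^{-d/4}\int b(\xi)\,e^{ih^{1/2}\tr((k^{-1}\nu k-\nu)\xi)}\,b_h(k,\xi)\,d\xi .
\]
Here $b_h$ is bounded in $C^\infty$, and it is close to $1$ because $b$ has small support. So $\Theta\psi$ has size $\asymp h^{-d/4}$ at the identity coset and is smooth at scale $h^{1/2}$. By nonstationary phase it decays rapidly away from that coset at the same scale. Along a subsequence, therefore, $\Theta\psi=v[\varphi_0]+o(1)$ with $0\ne\varphi_0\in L^2(\RR^d)$.

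Any weak limit of the forms $\langle fv[\varphi],v[\varphi']\rangle$ is invariant under translations and modulations. It is thus a multiple of the inner product, and the multiple is $\mu(f)$. Taking $\varphi=\varphi'=\varphi_0$ and comparing with \eqref{eq:proj} gives $\mu(f)=\bar\mu(f)$.
\end{proof}

\section{The dispersion estimate}\label{s:disp}

An observable $f$ is \emph{$\beta$-thin} if there is $N$ with the following property. For every $\Lambda>1$, all $h$ small enough in terms of $\Lambda$, and all $x\in X$, the set
\[
\{s\in[-\Lambda,\Lambda]: f(xu_\beta(s))>0\}
\]
is covered by $N$ intervals of length $1/\Lambda$.

\begin{prop}\label{p:up}
Let $\beta$ be a root, and let $f_\pm$ be $\pm\beta$-thin observables of order $r$, where $0\le r\le T/4$. Suppose that $H_\pm=H_\pm(h)$ satisfy
\[
\pm\beta(H_\pm)=T/2,\qquad T/2-r-|\gamma(H_\pm)|\to\infty\quad\text{for all roots }\gamma\ne\pm\beta .
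\]
If $g_\pm$ and $g_\pm^{H_\pm}$ are slow observables, then
\begin{equation}\label{eq:up}
\int\min\big(g_+^{H_+},g_-^{H_-}\big)\,d\mu_h\le2\|g_+-f_+\|_h+2\|g_--f_-\|_h+o(1).
\end{equation}
\end{prop}

The mechanism is as follows. Averaging along $u_\beta$ turns a Gaussian squeezed in one direction into a Gaussian squeezed in the opposite direction. This averaging preserves the norm of the part lying off the first thin set. It disperses the part lying on that set, which then misses the second thin set.

\begin{proof}
By symmetry we may assume $\beta>0$. Write $P=P_\beta$, $Q=Q_\beta$ and $U(s)=e^{sP}$, and let $\|\cdot\|$ be the norm of $L^2(X)$. Fix $\eta\in(0,1)$ and $\Lambda\ge2$, and put $t=\Lambda^4$. Implied constants do not depend on $\eta$ or $\Lambda$, but the $o(1)$ terms may.

\emph{Cutoffs.} Let
\[
\chi_\pm(x)=\sup_s\big(\min(1,f_\pm(xu_{\pm\beta}(s))/\eta)-\Lambda|s|\big),\qquad \tilde\chi_\pm=\chi_\pm^{H_\pm}.
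\]
Only $|s|\le1/\Lambda$ matters in the supremum. So $\chi_\pm$ has order $r$, $|E_{\pm\beta}\chi_\pm|\le\Lambda$, and $f_\pm(1-\chi_\pm)\le\eta$. The hypotheses give two facts.
\begin{enumerate}
\item[(i)] $P\tilde\chi_+$ and $Q\tilde\chi_-$ are $O(\Lambda)$. The derivatives of $\tilde\chi_\pm$ along all other root vectors and along $A$ are $o(h^{-1/2})$.
\item[(ii)] In any time interval of length $\Lambda^2$, an orbit of $P$ spends time $O(1/\Lambda)$ in $\{\tilde\chi_+>0\}$. The same holds for $Q$ and $\tilde\chi_-$.
\end{enumerate}

Let $v_\pm$ be the Gaussian vectors with $t_\beta=t^{\pm1}$ and all other parameters equal to $1$. Put
\[
\kappa=\big(\eta+\min(g_+^{H_+},g_-^{H_-})\big)^{1/2},\qquad w_\pm=\kappa v_\pm .
\]
Then $h^{1/2}\operatorname{Lip}\kappa\to0$. By \eqref{eq:dt}, the left side of \eqref{eq:up} is at most $\|w_-\|^2+o(1)$.

Let $\Phi_\pm=g_\pm(1-\chi_\pm)$, and fix $H_0$ with $e^{\beta(H_0)}=\Lambda^2$. We apply \eqref{eq:dt} to the parameters other than $t_\beta$, then \eqref{eq:squeeze}, and then \eqref{eq:transport}. In view of (i), this gives
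\[
\int\Phi_\pm^{H_\pm}|v_\pm|^2dx=\int\Phi_\pm^{H_\pm\mp H_0}d\mu_h+o(1)=\int\Phi_\pm\,d\mu_h+O(\Lambda^{-1})+o(1).
\]
Consequently
\begin{equation}\label{eq:defect}
\|(1-\tilde\chi_\pm)w_\pm\|^2\le\|g_\pm-f_\pm\|_h+2\eta+O(\Lambda^{-1})+o(1).
\end{equation}

Let $k_\sigma$ be the centred Gaussian density of variance $\sigma^2=t-t^{-1}$, and put
\[
\cK=t^{1/2}\int k_\sigma(s)U(s)\,ds .
\]
Convolution of Gaussians gives $\cK v_+=v_-+o(1)$, and hence $\cK w_+=w_-+o(1)$. With $w=(1-\tilde\chi_+)w_+$, we obtain
\begin{equation}\label{eq:split}
\|w_-\|\le\|(1-\tilde\chi_-)w_-\|+\|\cK w\|+\|\tilde\chi_-\cK(\tilde\chi_+w_+)\|+o(1).
\end{equation}
To bound the second and third terms we use the $\mathfrak{sl}_2$ identity
\begin{equation}\label{eq:sl2}
U(s)QU(-s)=Q+sD-s^2h_\beta P,\qquad D=[P,Q].
\end{equation}
By \eqref{eq:heis}, $Dv_+=iv_++o(1)$.

\emph{Uniform bound.} By (i), $\|(P-itQ)w\|=O(\Lambda)$ and $Dw=iw+o(1)$. Let $c(s)=\langle U(s)w,w\rangle$. Then
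\[
2c'(s)=it\big(\langle U(s)Qw,w\rangle+\langle U(s)w,Qw\rangle\big)+O(\Lambda).
\]
By \eqref{eq:sl2}, the bracket equals $is\,c(s)+o(1)(1+s^2)$. Solving the resulting equation gives, for each $s$,
\[
c(s)=e^{-ts^2/4}\|w\|^2+O\Big(\frac{\Lambda}{t^{1/2}+t|s|}\Big)+o(1).
\]
Now $\|\cK w\|^2=t\int k_{\sqrt2\sigma}(s)c(s)\,ds$, and $t\int k_{\sqrt2\sigma}(s)e^{-ts^2/4}ds=1$. By dominated convergence,
\begin{equation}\label{eq:unif}
\|\cK w\|^2=\|w\|^2+O(\Lambda^{-1}\log\Lambda)+o(1).
\end{equation}

\emph{Dispersion.} Let $\Xi=\int k_\sigma(s)\,U(s)|v_+|^2\,ds$, so that $\int\Xi\,dx=1$. By (ii), $k_\sigma$ gives mass $O(\Lambda^{-3})$ to the times that an orbit of $P$ spends in $\{\tilde\chi_+>0\}$. Cauchy--Schwarz then gives the pointwise bound
\[
|\cK(\tilde\chi_+w_+)|^2=O(\Lambda)\,\Xi .
\]
By \eqref{eq:sl2}, $\|Q\Xi\|_{L^1}\le2\|Qv_+\|+o(1)=O(\Lambda^{-2})+o(1)$. On each $Q$-segment of length $\Lambda^2$, we bound $\Xi$ by its mean plus its total variation. Using (ii) and averaging over $X$, we get
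\[
\int_{\{\tilde\chi_->0\}}\Xi\,dx=O(\Lambda^{-3})\big(1+\Lambda^2\|Q\Xi\|_{L^1}\big)=O(\Lambda^{-3})+o(1).
\]
So the third term in \eqref{eq:split} is $O(\Lambda^{-1})+o(1)$.

Insert this bound, \eqref{eq:unif} and \eqref{eq:defect} in \eqref{eq:split}, and square. Letting $h\to0$, then $\Lambda\to\infty$ and $\eta\to0$, proves \eqref{eq:up}.
\end{proof}

\section{Review of measure rigidity}\label{s:rig}

From now on $i$ denotes an index. We assume $n\ge5$, as we may by enlarging $C$. For $J\subset\{1,\dots,n\}$, let $\SL_J$ be the special linear group on the coordinates in $J$. Let $M_J$ be the identity component of the block diagonal subgroup of $G$ with blocks $J$ and $J^c$.

Let $\sigma$ be an ergodic $A$-invariant probability measure on $X$. Write $i\sim j$ if $i=j$, or if the leafwise measures of $\sigma$ along $u_{(i,j)}$ are not Dirac masses. We use the high entropy theorem and the symmetry of entropy (\cite{EK}, \cite[Theorem 2.2 and \S3]{EKL}) in the following form:
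\begin{quote}
The relation $\sim$ is an equivalence relation, and $\sigma$ is $\SL_J$-invariant for every class $J$ with $|J|\ge3$.
\end{quote}

The leafwise measures of $\mu$ agree almost everywhere with those of its ergodic components \cite[\S7]{EL}. Up to null sets, $X$ therefore splits into $A$-invariant sets $X_\cP$, indexed by the partitions $\cP$ of $\{1,\dots,n\}$. Say that $\cP$ \emph{separates} $\beta=(i,j)$ if $i$ and $j$ lie in different classes. By the compatibility of leafwise measures along a leaf \cite[\S2.1]{EKL}, we can remove a null set so that
\begin{equation}\label{eq:once}
\cP\text{ separates }\beta,\quad x\in X_\cP,\quad xu_\beta(s)\in X_\cP\quad\Longrightarrow\quad s=0 .
\end{equation}

The next lemma follows a standard argument; compare \cite{MT}.

\begin{lem}\label{l:levi}
For each $J$ with $n/2<|J|<n$ there is a countable union $Y_J$ of compact $M_J$-orbits such that the following holds. If $\sigma$ has a class $J_0$ with $|J_0|>n/2$, then either $\sigma=dx$, or $\sigma(Y_J)=1$ for some $J\supset J_0$.
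\end{lem}

\begin{proof}
By Ratner's theorem \cite{Ra}, almost every $\SL_{J_0}$-ergodic component of $\sigma$ is the invariant probability measure on a closed orbit $xS(x)$. Here $S(x)$ is a connected closed subgroup containing $\SL_{J_0}$, and $S(xa)=a^{-1}S(x)a$ for $a\in A$.

On a Grassmannian, the recurrent points of $\operatorname{Ad}a$ are fixed. Poincar\'e recurrence thus shows that $A$ normalizes $S(x)$, and ergodicity shows that $S(x)=S$ is constant. The Lie algebra of $S$ is then a sum of root spaces and a space of diagonal matrices.

Recurrence of the volume of $xS$ forces the roots of $S$ to sum to zero. Regard these roots as edges of a directed graph. Each vertex has equal in- and out-degree, so each edge lies on a cycle. The graph is transitive, hence symmetric. Therefore $S=S_0\times\RR^s$, where $S_0$ is a product of groups $\SL_{J'}$ over disjoint sets $J'$.

If $S=G$, then $\sigma=dx$. Otherwise let $J$ be the set $J'$ containing $J_0$, which is a proper subset. We use standard facts about lattices \cite{Rag,Mo}. The stabilizer $\Delta$ of $x$ in $S$ is a lattice, and it projects to a lattice in $S_0$ because $S_0$ has no compact factors. Irreducible lattices exist only in products of simple groups of one complex type, and $\SL_J$ is the only factor of its size. So the projection meets $\SL_J$ in a lattice. That lattice has finite abelianization, and its commutator subgroup lies in $\Delta$. Hence $\Delta_1=\Delta\cap\SL_J$ is a lattice, and $x\SL_J$ is compact.

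The centralizer of a finitely generated subgroup of a cocompact lattice meets that lattice cocompactly. By Borel density, $\Delta_1$ has the same centralizer as $\SL_J$. The product of $\SL_J$ and its centralizer thus has a compact orbit through $x$, and so does its identity component $M_J$.

Let $Y_J$ be the union of the compact orbits $xM_J$ for which $x\SL_J$ is also compact. For $x=\Gamma y$, the finitely generated group $\Gamma\cap y\SL_Jy^{-1}$ determines $y$ modulo the normalizer of $\SL_J$. This normalizer contains $M_J$ with finite index, so there are only countably many such orbits.
\end{proof}

\section{Mass estimates}\label{s:mass}

The theorem follows from two bounds.

\begin{prop}\label{p:small}
For each $\epsilon\in(0,1/4)$ there are $c_\epsilon,C_\epsilon>0$, depending only on $\epsilon$, such that
\[
\sum_\cP\mu(X_\cP)\le C_\epsilon e^{-c_\epsilon n},
\]
where the sum is over the partitions whose classes all have at most $(1-\epsilon)n$ elements.
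\end{prop}

\begin{prop}\label{p:levi}
There are absolute constants $c_0,C_0>0$ such that, if $n/2<|J|<n$ and $Y$ is a finite union of compact $M_J$-orbits, then $\mu(Y)\le C_0e^{-c_0n}$.
\end{prop}

\begin{proof}[Proof of the theorem]
Choose an absolute $\epsilon\in(0,1/4)$ with $\sum_{k\le\epsilon n}\binom nk\le e^{c_0n/2}$. By Lemma \ref{l:levi}, almost every non-Haar ergodic component of $\mu$ is either counted in Proposition \ref{p:small}, or carried by some $Y_J$ with $|J^c|<\epsilon n$. The bound of Proposition \ref{p:levi} passes to the countable union $Y_J$. So the non-Haar components have total mass at most $C_\epsilon e^{-c_\epsilon n}+C_0e^{-c_0n/2}$. This is \eqref{eq:main}.
\end{proof}

\subsection{Components without a large class}

We need a lemma on tournaments, that is, orientations of the complete graph on $\{1,\dots,n\}$. Its proof uses the sampling method of \cite{GGR}. Given a tournament and a set $I$ of vertices, let $\mathcal G_I$ be the graph which joins $i\in I$ to $j\notin I$ whenever $j\to i$.

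\begin{lem}\label{l:tour}
Fix any tournament, and let $I$ be uniformly random. The probability that $\mathcal G_I$ has no connected component with more than $(1-\epsilon)n$ vertices is at most $C_\epsilon e^{-c_\epsilon n}$.
\end{lem}

\begin{proof}
We may take $n$ large in terms of $\epsilon$. On the event in question, there is a colouring by $\{0,1\}$ which is constant on components and uses each colour at least $\epsilon n$ times.

Call a vertex typical if its in- and out-degrees both exceed $\epsilon n/20$. Among any $k$ vertices one has out-degree at least $(k-1)/2$, and likewise for in-degree. So at most $\epsilon n/5+2$ vertices are atypical.

A random choice gives a set $V$, with $|V|\le\epsilon n/100$, in which every typical vertex has at least $\epsilon^2n/8000$ in-neighbours and as many out-neighbours. Fix this $V$. Except with exponentially small probability, every typical vertex has an in-neighbour in $V\setminus I$ and an out-neighbour in $V\cap I$.

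Condition on such a set $V\cap I$, and fix a colouring of $V$. Each typical $z\notin V$ then gets a label in $\{0,1\}^2$: the colour forced on $z$ if $z\in I$, followed by the colour forced on $z$ if $z\notin I$. These are the colours of its first in-neighbour in $V\setminus I$ and of its first out-neighbour in $V\cap I$.

At most $\epsilon n/2$ vertices have no label. If both colours are used $\epsilon n$ times, there are therefore two possibilities. Either one of the labels $01$, $10$ occurs at least $\epsilon n/8$ times, or both $00$ and $11$ occur at least $\epsilon n/4$ times. In each case the labels provide at least $\epsilon n/16-1$ disjoint pairs $z\to z'$ for which the second entry at $z$ differs from the first entry at $z'$.

For such a pair, the event $\{z\notin I,\ z'\in I\}$ would create an edge between the two colours. These events are independent, each of probability $1/4$. Summing over the colourings of $V$ gives the bound $2^{\epsilon n/100}(3/4)^{\epsilon n/16-1}$, which decays exponentially.
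\end{proof}

\begin{proof}[Proof of Proposition \ref{p:small}]
Let $m$ be the sum in the statement, and let $\cP$ range over the partitions in that sum. For each integer $k$, take a compact subset of $X_\cP$ missing less than $1/k$ of its measure. Take a Lipschitz function with values in $[0,1]$, equal to $1$ on this set and supported in a small neighbourhood of it.

If the neighbourhood is small enough, the function is within $2/k$ of $1_{X_\cP}$ in $L^1(\mu)$. By \eqref{eq:once} and compactness, its support then also contains no pair $x$, $xu_\beta(s)$ with $\beta$ separated and $1/k\le|s|\le2k$.

Let $k=k(h)$ tend to infinity slowly enough. We obtain observables $f_\cP$, and $\omega(h)\to\infty$ with $\omega=o(T)$, such that:
\begin{itemize}
\item $f_\cP$ has order $\omega/2$, and is $\beta$-thin whenever $\cP$ separates $\beta$;
\item $\|f_\cP^H-f_\cP\|_h\to0$ uniformly for $|H|\le2\omega$;
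\item $f=\max_\cP f_\cP$ satisfies $\int f\,d\mu_h\to m$.
\end{itemize}

For $I\subset\{1,\dots,n\}$ put $H_I=(T/2-2\omega)\sum_{i\in I}e_i$. The observables $f_\cP^{H_I}$ are slow. Suppose that $i\in I\setminus I'$, that $j\in I'\setminus I$, and that both $\cP$ and $\cP'$ separate $\beta=(i,j)$. Apply Proposition \ref{p:up} with $f_+=f_\cP$, $f_-=f_{\cP'}$, and
\[
H_+=H_I+\omega(e_i-e_j),\quad H_-=H_{I'}-\omega(e_i-e_j),\quad g_\pm=f_\pm^{\mp\omega(e_i-e_j)} .
\]
It gives
\begin{equation}\label{eq:excl}
\int\min\big(f_\cP^{H_I},f_{\cP'}^{H_{I'}}\big)\,d\mu_h\to0 .
\end{equation}

Fix $\eta>0$, and call $(I,\cP)$ active at $x$ if $f_\cP^{H_I}(x)>\eta$. Write $i\to j$ if some active pair has $i\in I$, $j\notin I$ and $\cP$ separating $(i,j)$. By \eqref{eq:excl}, outside a set of $\mu_h$-measure $o(1)$ we never have both $i\to j$ and $j\to i$.

For such $x$, complete these arrows to a tournament. If $(I,\cP)$ is active, then every edge of $\mathcal G_I$ lies within a class of $\cP$. Lemma \ref{l:tour} therefore gives
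\[
2^{-n}\sum_If^{H_I}(x)\le\eta+C_\epsilon e^{-c_\epsilon n}.
\]
Integrate against $\mu_h$, use \eqref{eq:stat}, and let $h\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Closed orbits of large Levi subgroups}

We first explain informally why another argument is needed. For $J=\{1,\dots,n-1\}$, the roots transverse to $Y$ only forbid returns near $Y$ at lags $H$ with $0\le H_j-H_n\le T$ for all $j$ and $\max_j(H_j-H_n)=T$. The set
\[
\Big\{H:\ \sum_j(H_j-H_n)\in(0,T)\bmod nT\Big\}
\]
avoids all these differences and has density $1/n$.

We will use the roots \emph{tangent} to $Y$ as well. The limit measure may be invariant along them, but a point near $Y$ also has a small transverse displacement. If the point is about to leave the neighbourhood of $Y$ in the direction $e_j$, this displacement fixes its position along $u_{(i,j)}$ for most $i$.

The second ingredient is that an event which is not exponentially rare depends little on most coordinates of $H$, once the other coordinates are averaged out. This is the entropy argument behind Chang's inequality; see \cite{IMR}. Put $W=T/100$. For $I\subset\{1,\dots,n\}$, let $\cA_If$ be the average of $f^H$ over $H\in[0,W]^I$, with the other coordinates equal to zero.

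\begin{lem}\label{l:ent}
Let $f$ be an observable of order $W$, with $\limsup\int f\,d\mu_h\le m$ and $0<m\le1$. There are numbers $d_i=d_i(h)\ge0$, $i\in I$, such that
\[
\frac1{|I|}\sum_{i\in I}d_i\le m\sqrt{\frac{2\log(e/m)}{|I|}}+o(1),
\]
and such that, uniformly for $0\le s\le W$,
\[
\|(\cA_If)^{se_i}-\cA_If\|_h\le8d_i+o(1),\qquad
\|(\cA_{I\setminus\{i\}}f)^{se_i}-\cA_If\|_h\le9d_i+o(1).
\]
\end{lem}

\begin{proof}
Write $g=\cA_If$ and $g_i=\cA_{I\setminus\{i\}}f$, and put $d_i=W^{-1}\int_0^W\|g_i^{se_i}-g\|_h\,ds$.

If $g(x)>0$, then $H\mapsto f^H(x)/g(x)$ is a probability density with respect to normalized Lebesgue measure on $[0,W]^I$. Its relative entropy is at most $\log(1/g(x))$, and its marginals are $s\mapsto g_i^{se_i}(x)/g(x)$. The relative entropies of the marginals sum to at most that of the density. Pinsker's inequality and Cauchy--Schwarz give
\[
\frac1{|I|}\sum_i\frac1W\int_0^W|g_i^{se_i}(x)-g(x)|\,ds\le g(x)\sqrt{\frac{2\log(e/g(x))}{|I|}} .
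\]
The function $y\sqrt{\log(e/y)}$ is increasing and concave on $[0,1]$. The first claim follows from Jensen's inequality and \eqref{eq:stat}.

For $s,s'\in[0,W/2]$, \eqref{eq:stat} gives
\[
\|g^{se_i}-g\|_h\le\|g-g_i^{s'e_i}\|_h+\|g_i^{(s+s')e_i}-g\|_h+o(1).
\]
Averaging in $s'$ bounds the left side by $4d_i+o(1)$. Two such steps give $8d_i+o(1)$ for $|s|\le W$. Finally,
\[
\|g_i^{se_i}-g\|_h\le\|g_i^{s'e_i}-g\|_h+\|g^{(s'-s)e_i}-g\|_h+o(1),
\]
and we average over $s'\in[0,W]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:levi}]
Let $m=\mu(Y)>0$, and put $R=W/3$.

\emph{Coordinates near $Y$.} Each point near $Y$ is uniquely of the form $x=z\exp Z$, where $z\in Y$ and $Z$ is a small matrix whose $J\times J$ and $J^c\times J^c$ blocks vanish. Right translation by $y\in M_J$ replaces $Z$ by $y^{-1}Zy$, as long as both are small. Using maximum norms, put $\Omega_\ell=\{|Z|<e^{-\ell}\}$. For $j\in J$ put
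\[
p_j=-\log|\text{row $j$ of }Z|,\qquad q_j=-\log|\text{column $j$ of }Z| ,
\]
allowing the value $+\infty$.

For $H\in\RR^J$, translation by $a(H)$ replaces $(p_j,q_j)$ by $(p_j-H_j,\,q_j+H_j)$. So for large $\ell$ and any $x$, the connected components of $\{H\in\RR^J:xa(H)\in\Omega_\ell\}$ are boxes. Each is cut out by the conditions $p_j>\ell$ and $q_j>\ell$, $j\in J$.

Let $\tau_\ell$ equal $1$ on $\Omega_{\ell+1}$, vanish outside $\Omega_\ell$, and be affine in $\log|Z|$ in between. It has order $\ell$. Choose $L=L(h)\to\infty$ so slowly that $L^4=o(T)$ and $\mu_h(\Omega_{L^4})\to m$. Then also $\mu_h(\Omega_{L-1})\to m$.

Let $\zeta(y)=\min(1,\max(0,2-y))$. Let $\theta<1/8$ be an absolute constant, to be chosen below. For distinct $i,j\in J$ define
\begin{gather*}
\varrho_j=\frac{\min(p_j,R)}{\min(q_j,R)},\qquad b_j=\tau_{L^2}\,\zeta(2p_j/R),\\
f_j=\tau_L\,\zeta(\varrho_j/\theta),\qquad f_{ij}=f_j\,\big(1-\zeta(\varrho_i/(4\theta))\big).
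\end{gather*}
The observables $b_j$, $f_j$ and $f_{ij}$ have order $R$.

\emph{Step 1: with $\delta=1/2500$, for each $j\in J$,}
\begin{equation}\label{eq:wall}
\int b_j\,d\mu_h\ge\delta m+o(1).
\end{equation}
Write $\tau=\tau_{L^2}$, $s=R/4=T/1200$ and $\alpha=\|\tau^{se_j}-\tau\|_h$. If $x\in\Omega_{L^2+1}$ and $p_j\ge R/2$, then $xa(se_j)\in\Omega_{L^2+1}$. So $(\tau-\tau^{se_j})_+\le b_j$ outside a set of measure $o(1)$. By \eqref{eq:stat}, $\alpha\le2\int b_j\,d\mu_h+o(1)$. In the same way, $\mu_h(\Omega_{L^4})\to m$ implies $\|\tau^H-\tau\|_h\to0$ for $|H|\le L^3$.

Take $l\notin J$ and $\beta=(j,l)$. The set $Y$ is disjoint from $Yu_{\pm\beta}(s')$ for small $s'\ne0$, and hence for all $s'\ne0$ by $A$-invariance. By compactness, $\tau$ is both $\beta$-thin and $-\beta$-thin. Apply Proposition \ref{p:up} with $r=L^2$ and
\[
f_\pm=\tau,\qquad g_\pm=\tau^{\mp se_j},\qquad H_\pm=\pm\big(\tfrac T2e_j-L^3(e_j+e_l)\big).
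\]
Moving in $599$ steps of length $s$ and using \eqref{eq:stat} at each step, we find $\|g_\pm^{H_\pm}-\tau\|_h\le599\alpha+o(1)$. So \eqref{eq:up} gives $m-1198\alpha\le4\alpha+o(1)$, and \eqref{eq:wall} follows.

\emph{Step 2: $f_{ij}$ is $(i,j)$-thin.} Where $f_{ij}>0$ we have $\varrho_i\ge2\varrho_j$. Hence
\[
\min(p_i,R)\ge\sqrt2\min(p_j,R)\quad\text{or}\quad\min(q_j,R)\ge\sqrt2\min(q_i,R).
\]
All four minima are at least $L$. In the first case row $j$ is nonzero and $|\text{row }i|\le e^{-L/3}|\text{row }j|$. In the second case column $i$ is nonzero and $|\text{column }j|\le e^{-L/3}|\text{column }i|$.

Translation by $u_{(i,j)}(s)$ subtracts $s$ times row $j$ from row $i$, and adds $s$ times column $i$ to column $j$. It leaves row $j$ and column $i$ unchanged. On a bounded segment, each of the two cases therefore confines $s$ to an interval of length $2e^{-L/3}$.

\emph{Step 3: little is lost in passing from $f_j$ to $f_{ij}$.} We claim that
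\begin{equation}\label{eq:corner}
\|f_j-f_{ij}\|_h\le576\,\theta^2m+o(1).
\end{equation}
Fix $x$. Consider a component of $\{H\in\RR^{\{i,j\}}:xa(H)\in\Omega_L\}$. It is a rectangle, with side lengths $\ell_i,\ell_j\le\infty$.

Where $f_j-f_{ij}>0$, we have $L<p_k\le8\theta\min(R,L+\ell_k)$ for $k=i,j$. Since $8\theta<1$, this gives
\[
0<p_k-L\le8\theta\min(R,\ell_k),\qquad k=i,j.
\]
This set occupies at most a fraction $64\theta^2$ of the corner of the rectangle defined by $0<p_k-L<\min(R,\ell_k)$, $k=i,j$. If the set meets $[0,W]^2$, that corner lies in $[-W,2W]^2$. Summing over the rectangles,
\[
\int_{[0,W]^2}(f_j-f_{ij})^H(x)\,dH\le64\theta^2\int_{[-W,2W]^2}\tau_{L-1}^H(x)\,dH .
\]
Integrating in $x$ and using \eqref{eq:stat} gives \eqref{eq:corner}.

\emph{Step 4: the averages $g_j=\cA_Jf_j$ overlap.} We claim that
\begin{equation}\label{eq:lower}
\int\min(g_i,g_j)\,d\mu_h\ge\frac\theta{27}\int b_ib_j\,d\mu_h+o(1).
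\end{equation}
Fix $x$. Consider a component of $\{s:xa(se_j)\in\Omega_{L+1}\}$ which contains a point of $[W/3,2W/3]$ where $b_j>0$. On this interval $\ell=p_j+q_j$ is constant, and $\ell\ge2L^2$. The set where $b_j>0$ has length at most $\min(R,\ell)$.

The same interval contains the set where $L+1<p_j\le\frac\theta2\min(R,\ell)$. There $q_j\ge\ell/2$, so $f_j=1$. This set lies in $[0,W]$, and for small $h$ its length is at least $\frac\theta3\min(R,\ell)$. Summing over the components,
\[
\int_0^Wf_j^{se_j}\,ds\ge\frac\theta3\int_{W/3}^{2W/3}b_j^{se_j}\,ds .
\]
It follows that both $g_i$ and $g_j$ are at least $\theta/27$ times the average of $(b_ib_j)^H$ over those $H\in[0,W]^J$ with $H_i,H_j\in[W/3,2W/3]$. Together with \eqref{eq:stat}, this proves \eqref{eq:lower}.

\emph{Step 5: the uncertainty principle bounds the overlap.} Apply Lemma \ref{l:ent} to $f_j$ with $I=J\setminus\{j\}$, and denote the resulting numbers by $d_{ij}$. Put
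\[
F_{ij}=\frac1W\int_0^W\big(\cA_{J\setminus\{i,j\}}f_{ij}\big)^{s(e_i+e_j)}\,ds .
\]
Averaging the conclusions of the lemma in the direction $e_j$, and using \eqref{eq:corner}, we get
\begin{equation}\label{eq:near}
\|g_j^{We_i}-g_j\|_h\le8d_{ij}+o(1),\qquad\|g_j-F_{ij}\|_h\le9d_{ij}+576\,\theta^2m+o(1).
\end{equation}

The function $F_{ij}$ is an average of translates $f_{ij}^H$ with $H_i=H_j$. These translations preserve the parameter along $u_{(i,j)}$. For fixed $k$, random sampling gives an average of $k$ of these translates within $k^{-1/2}$ of $F_{ij}$ in $L^2(\mu_h)$. By Step 2 this finite average is $(i,j)$-thin, and it has order $2W$.

Apply Proposition \ref{p:up} with $\beta=(i,j)$. Take for $f_+$ and $f_-$ these approximations of $F_{ij}$ and $F_{ji}$, and take
\[
H_\pm=\pm25W(e_i-e_j),\qquad g_+=g_j^{-5We_i},\qquad g_-=g_i^{-5We_j}.
\]
Put $H_*=-25W(e_i+e_j)$. For $0\le l\le45$ the observables $g_j^{H_*+lWe_i}$ have order $47W$, so they are slow. The last of them is $g_+^{H_+}$. By \eqref{eq:stat} and \eqref{eq:near},
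\[
\|g_+^{H_+}-g_j^{H_*}\|_h\le360\,d_{ij}+o(1),
\]
and in the same way $\|g_-^{H_-}-g_i^{H_*}\|_h\le360\,d_{ji}+o(1)$. Also,
\[
\|g_+-f_+\|_h\le49\,d_{ij}+576\,\theta^2m+k^{-1/2}+o(1),
\]
and likewise for $g_--f_-$. We remove the translation $H_*$ by \eqref{eq:stat}, and let $k\to\infty$ after $h\to0$. This gives
\begin{equation}\label{eq:upper}
\int\min(g_i,g_j)\,d\mu_h\le500\,(d_{ij}+d_{ji})+2304\,\theta^2m+o(1).
\end{equation}

\emph{Conclusion.} The $b_j$ are supported in $\Omega_L$. By Cauchy--Schwarz and \eqref{eq:wall},
\[
\sum_{i\ne j}\int b_ib_j\,d\mu_h\ge(\delta^2|J|^2-|J|)\,m+o(1).
\]
Average \eqref{eq:lower} and \eqref{eq:upper} over the pairs $i\ne j$ in $J$, and use the bound on the $d_{ij}$ from Lemma \ref{l:ent}. Letting $h\to0$ and dividing by $m$, we obtain
\[
\frac\theta{27}\Big(\delta^2-\frac1{|J|-1}\Big)\le1000\sqrt{\frac{2\log(e/m)}{|J|-1}}+2304\,\theta^2 .
\]
Choose $\theta=10^{-6}\delta^2$. For $n$ larger than an absolute constant, the square root is then bounded below by an absolute positive constant. Since $|J|>n/2$, this gives $\log(e/m)\ge c_0n$. The remaining values of $n$ are covered by enlarging $C_0$.
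\end{proof}

\noindent\textbf{Remark.} The constants are effective but poor, so \eqref{eq:main} has content only for large $n$. The theorem does not give quantum unique ergodicity for any fixed $n$. The proof only compares times whose difference is at most $T$ along every root, and we do not know how to exclude returns to a singular set at much longer lags.

\end{document}
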